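\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Seg}{\mathsf{Seg}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Frac}{\mathsf{Frac}}
\newcommand{\Set}{\mathsf{Set}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Weak $n$-categories as categories of fractions]{Weak $n$-Categories as Categories of Fractions of Strict $n$-Categories}
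\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{calculus of fractions, localizations, strict $n$-categories, weak $n$-categories, homotopy types, multicategories}

\begin{abstract}
This paper introduces a calculus of fractions for strict $n$-categories and shows that every weak $n$-category is the category of fractions of a strict one. The construction gives an equivalence of homotopy theories. In particular, the claim of Kapranov and Voevodsky that strict $n$-groupoids model homotopy $n$-types becomes true when inverses are replaced by an Ore condition.
\end{abstract}

\maketitle

\section{Introduction}
Taking fractions is one of the ways in which weak higher categories arise from strict ones. When a class of arrows in a category satisfies the conditions of Gabriel and Zisman \cite{GZ}, every arrow of the localization is a fraction $fw^{-1}$. Pronk \cite{Pr} extended this calculus to dimension two in order to describe \'etendues and stacks. Her construction returns a bicategory even when it is applied to a strict 2-category, because composing two fractions involves a choice. For the localization of a category, Paoli and Pronk \cite{PP} showed that this weakness can be moved from the composition to the objects, by working with weakly globular double categories. Their paper joins two lines of research: the search for explicit descriptions of localizations, and the search for models of weak higher categories that are as strict as possible. It leads to two questions. Is there a calculus of fractions in every dimension? And which weak $n$-categories can it produce from strict ones?

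From dimension three on, the second question meets a well-known obstruction. Kapranov and Voevodsky \cite{KV} claimed that strict $n$-categories in which all cells are weakly invertible model all homotopy $n$-types. Simpson \cite{Simpson} showed that they already miss the 3-type of $S^2$. The remedies proposed since then each give up one of the laws of a strict $n$-category. Gray-categories give up strict interchange \cite{GPS}, and weakly globular $n$-fold categories give up globularity \cite{Paoli}. Simpson conjectured that it is enough to give up strict units; Joyal and Kock \cite{JK} confirmed this for simply connected 3-types. Henry \cite{Henry} and Chanavat and Hadzihasanovic \cite{CH} proved versions of the conjecture in all dimensions, in which strict composition is restricted to round diagrams.

One can keep all the laws if one allows arbitrary localizations. Indeed, every homotopy type is the classifying space of a category \cite{Thomason}, and hence of a strict $n$-category for any $n\ge 1$; see \cite{Gagna,OpenAI} for the resulting homotopy theories. However, the dimension of the model is then unrelated to the dimension of the space, and its $k$-cells do not describe the $k$-th homotopy group. The localization of an $n$-category is in general not an $n$-category \cite[6.5.5]{SimpsonLim}.

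In this paper we keep all the laws, as well as the dimension, and replace inverses by fractions. A \emph{marked} strict $n$-category $C$ comes with a class of cells, of any positive dimensions, that are to be inverted. We write $LC$ for its localization, which a priori has higher homotopy in all degrees. We say that $C$ \emph{admits a calculus of fractions} if one Ore condition holds in each of its iterated hom-categories (Definitions \ref{ore} and \ref{calculus}). This condition specializes to the axioms of Gabriel and Zisman and to those of Pronk. It answers the first question as follows.

\begin{thm}\label{introA}
If a marked strict $n$-category $C$ admits a calculus of fractions, then $LC$ is a weak $n$-category. Its homs are filtered colimits
$$
(LC)(x,y)\simeq\colim_{x'\to x\ \mathrm{marked}}L\big(C(x',y)\big),
$$
and each of its $k$-cells is a fraction, whose numerator is a $k$-cell of $C$ and whose denominator is a list of marked cells of dimensions $1,\dots,k$.
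\end{thm}

Our main result is that the answer to the second question is: all of them. Let $0\le d\le n\le\omega$, with $d$ finite. We write $\Cat_{n,d}$ for the $\infty$-category of weak $n$-categories whose cells above dimension $d$ are invertible. So $\Cat_{n,n}$ consists of the weak $n$-categories and $\Cat_{\omega,d}$ of the $(\infty,d)$-categories. Let $\Frac_{n,d}$ be the ordinary category of marked strict $n$-categories that admit a calculus of fractions and in which all cells above dimension $d$ are marked. Its arrows are the strict functors that preserve marked cells. Let $\calW$ be the class of arrows that induce an equivalence of categories of fractions.

\begin{thm}\label{introB}
The functor $L$ induces an equivalence of $\infty$-categories
$$
\Frac_{n,d}[\calW^{-1}]\simeq\Cat_{n,d}.
$$
In particular, every weak $n$-category is the category of fractions of a strict $n$-category, and every $(\infty,d)$-category is the category of fractions of a strict $\omega$-category.
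\end{thm}

The objects on the left satisfy associativity, unitality, interchange and globularity strictly, and they carry no coherence data. For finite $n$ they are the models of a single first-order sentence (Proposition \ref{elementary}). When $d=0$ every cell is marked, so admitting a calculus of fractions is a property of a strict $n$-category. We then speak of an \emph{Ore $n$-category}, and we obtain a corrected form of the statement of Kapranov and Voevodsky.

\begin{thm}\label{introC}
For $0\le n\le\omega$, the classifying space functor identifies the homotopy theory of Ore $n$-categories with that of homotopy $n$-types (all homotopy types when $n=\omega$). Every element of the $k$-th homotopy group of the classifying space is a fraction whose numerator is a $k$-cell.
\end{thm}

Theorem \ref{introA} builds on known cases. Besides \cite{GZ,Pr}, there is the description of the homs of a bicategory of fractions as filtered colimits by Bustillo Vazquez, Pronk and Szyld \cite{BPS}, on whose axioms our Ore condition is modelled. There are also several calculi for $(\infty,1)$-categories \cite{Cis,CKL,AC}, and we use the Yoneda argument of \cite[\S7.2]{Cis}.

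The proof of Theorem \ref{introB} starts from Hermida's method of replacing a coherent structure by a multicategory \cite{Her1,Her2}, which is also the starting point of \cite{CH}. A weak algebra for a polynomial monad has an underlying multicategory. The envelope of this multicategory has a strict algebra of objects, and it recovers the original algebra by a calculus of fractions. By the slice construction of Baez and Dolan \cite{BD}, the multicategory is itself a weak algebra for a polynomial monad, in categories of one dimension lower. So the step can be repeated in the homs. We show that the repetition converges to a strict $n$-category, and that the Ore condition survives it.

Here is the plan of the paper. Section \ref{background} places strict and weak higher categories in a common setting and recalls their localizations. Section \ref{fractions} develops the calculus of fractions and proves Theorem \ref{introA}. Section \ref{envelopes} is about multicategories and their envelopes, which are used in Section \ref{construction} to build the strict models. Theorems \ref{introB} and \ref{introC} are proved in Section \ref{homotopy}, and Section \ref{conc} lists some remaining questions.

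\section{Strict and weak higher categories}\label{background}
In this section we fix our notation and recall the standard facts on higher categories that we need. We write $\calS$ for the $\infty$-category of spaces. Limits, colimits and uniqueness are understood in the $\infty$-categorical sense.

\subsection{Flagged categories}
Let $\Delta^\omega$ be the category of sequences $([k_1],[k_2],\dots)$ of objects of $\Delta$ with $k_i=0$ for almost all $i$. Note that $\Delta^\omega\cong\Delta\times\Delta^\omega$.

\begin{dfn}
A \emph{flagged category} is a functor $B\colon(\Delta^\omega)^{\op}\to\calS$ that satisfies the Segal condition in each variable and that, whenever $k_i=0$, is constant in the variables after the $i$-th. We write $\Seg$ for the $\infty$-category of flagged categories.
\end{dfn}

These are iterated Segal spaces without a completeness condition; the name comes from \cite{AF}. Splitting off the first variable, a flagged category is the same as a Segal object $B_\bullet$ in $\Seg$ for which $B_0$ is constant. We call $B_0$ the space of objects. The fibres of $B_1\to B_0\times B_0$ are the \emph{homs} $B(x,y)$, and they are again flagged categories. The set-valued flagged categories are precisely the strict $\omega$-categories. So these form a \emph{full} subcategory of $\Seg$.

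The boundaries of cells will be called \emph{frames}. There is one frame $\emptyset$ of length $0$, and $B(\emptyset)=B$. A frame $\sigma=(x,y;\sigma')$ of length $k+1$ consists of two objects of $B$ and a frame $\sigma'$ of length $k$ in $B(x,y)$, and $B(\sigma)=B(x,y)(\sigma')$. We call the $B(\sigma)$ the \emph{iterated homs} of $B$. When $\sigma$ has length $k$, the objects of $B(\sigma)$ are the $k$-cells with boundary $\sigma$.

We say that $B$ is \emph{$n$-dimensional} if $B(\sigma)$ is a set, that is, constant and discrete, for all $\sigma$ of length $n$. It is $(-1)$-dimensional if it is empty or terminal, and it is always $\omega$-dimensional. A strict $n$-category is an $n$-dimensional strict $\omega$-category.

From now on we fix an integer $d\ge0$. Let $\Cat_d\subset\Seg$ consist of the flagged categories that are constant in the variables after the $d$-th, and that give a complete Segal space whenever all variables but one are fixed. These are the complete $d$-fold Segal spaces \cite[\S2]{JFS}, so $\Cat_d$ is the $\infty$-category of $(\infty,d)$-categories \cite{BSP}. For $n\ge d$, its $n$-dimensional objects form $\Cat_{n,d}$. The objects of $\Cat_{n,n}$ are equivalent to Tamsamani's weak $n$-categories \cite{Hau}. The subcategory $\Cat_d$ is closed under limits, coproducts and filtered colimits, which are all computed pointwise. Taking homs commutes with limits and filtered colimits.

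\begin{lma}\label{whitehead}
A map $f\colon X\to Y$ in $\Cat_d$ is an equivalence if and only if $X(\sigma)\to Y(f\sigma)$ is essentially surjective for every frame $\sigma$ of $X$.
\end{lma}

\begin{proof}
For frames of length at least $d$ the iterated homs are spaces, and their homs are path spaces. So $X(\sigma)\to Y(f\sigma)$ is an equivalence by Whitehead's theorem. Now use downward induction on the length, and the fact that a fully faithful and essentially surjective map in $\Cat_d$ is an equivalence.
\end{proof}

\subsection{Markings and localization}
\begin{dfn}
A \emph{marking} of a flagged category consists, for each $k\ge1$, of a union of components of its space of $k$-cells. We require that identities be marked, that any composite of marked $k$-cells be marked, and that all cells of dimension greater than $d$ be marked. A flagged category with a marking is a \emph{marked category}. We write $\Seg^+$ for the $\infty$-category of marked categories and the maps that preserve marked cells.
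\end{dfn}

Marked cells are stable under whiskering, and the homs of a marked category are marked categories. We mark an object of $\Cat_d$ by its invertible cells. This makes $\Cat_d$ a reflective subcategory of $\Seg^+$, and the reflection
$$
L\colon\Seg^+\to\Cat_d
$$
is the \emph{localization}. For finite $m\ge-1$ we write $L_m$ for the reflection onto the $m$-dimensional objects of $\Cat_d$. We will use the following standard facts; see \cite{Rezk} for cartesian closure, and \cite{GH} for completion and change of enrichment.

\begin{itemize}
\item[{\bf L1}] The functors $L$ and $L_m$ preserve finite products. Indeed, their targets are closed under exponentials, and a cell of a functor category is invertible when its values at objects are. So a map $P\times Q\to Z$ that inverts marked cells factors uniquely through $P\times LQ$, and then through $LP\times LQ$.
\item[{\bf L2}] By {\bf L1} we may apply $L$ to the homs of a marked category $B$. This gives a flagged category $B^L$ with the same space of objects. We mark its 1-cells that are equivalent to images of marked 1-cells, and its invertible higher cells. Every marked map from $B$ to an object of $\Cat_d$ factors uniquely through $B^L$, so $LB\simeq L(B^L)$. The same holds for $m$-dimensional targets when $L_{m-1}$ is applied to the homs.
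\item[{\bf L3}] The map $B\to LB$ is essentially surjective. It is also fully faithful if the homs of $B$ lie in $\Cat_d$ and all marked cells are invertible.
\item[{\bf L4}] A map in $\Cat_d$ that is inverted by all the $L_m$ is an equivalence. Indeed, for $m\ge d$ the functor $L_m$ truncates the spaces of $d$-cells with a given boundary and then completes, so this follows from Lemma \ref{whitehead}.
\end{itemize}

The next lemma lets us argue by induction even when there is no top dimension.

\begin{lma}\label{shift}
Let $f\colon B\to B'$ be a map of marked categories that is an equivalence on spaces of objects. Suppose that every marked 1-cell of $B'$ lies in the component of the image of a marked 1-cell of $B$. If $m\ge0$ and $L_{m-1}$ inverts all the maps $B(x,y)\to B'(fx,fy)$, then $L_m$ inverts $f$.
\end{lma}

\begin{proof}
After applying $L_{m-1}$ to the homs, $f$ becomes an equivalence of marked categories. Now use {\bf L2}.
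\end{proof}

\section{The calculus of fractions}\label{fractions}
We first study how to invert 1-cells when the homs have already been localized. Then we repeat this in all dimensions.

\subsection{The Ore condition}
Call a marked category $A$ \emph{locally complete} if its homs lie in $\Cat_d$ and its marked cells of dimension at least 2 are the invertible ones. For instance, $B^L$ is locally complete. Such an $A$ has an underlying $\infty$-category $\calA$, whose mapping spaces are the spaces of objects of the $A(x,y)$, and its homs form a functor $\calA^{\op}\times\calA\to\Cat_d$. We denote whiskering with a 1-cell by juxtaposition.

\begin{dfn}\label{ore}
A locally complete marked category $A$ satisfies the \emph{Ore condition} if the following holds. Suppose that we are given a marked 1-cell $w\colon y'\to y$, an object $x$, a frame $\sigma$ of $A(x,y')$ and an object $e$ of $A(x,y)(w\sigma)$. Then there are a marked 1-cell $v\colon x'\to x$ and an object $u$ of $A(x',y')(\sigma v)$ such that
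$$
wu\simeq ev\quad\mbox{ in }A(x',y)(w\sigma v).
$$
\end{dfn}

\begin{eg}\label{lowdim}
For the empty frame the condition asks for a square that commutes up to equivalence,
$$
\xymatrix@R=1.8em{x'\ar@{-->}[r]^u\ar@{-->}[d]_v & y'\ar[d]^w\\ x\ar[r]_e & y\rlap{\,.}}
$$
In an ordinary category, the case of length 1 says that $wf=wg$ implies $fv=gv$ for some marked $v$. So we recover the conditions of Gabriel and Zisman. In a 2-category, the case of length 1 says that a 2-cell $wf\Rightarrow wg$ can be divided by $w$ after whiskering with a marked arrow. The case of length 2 says that $w\alpha=w\beta$ implies $\alpha v=\beta v$ for some marked $v$. These are Pronk's axioms in the form given in \cite{BPS}. In general, if $A$ is $n$-dimensional, only the lengths $0,\dots,n$ impose a condition.
\end{eg}

As in dimension two \cite{PS,BPS}, no separate axiom is needed for invertible cells.

\begin{lma}\label{invertible}
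Let $A$ satisfy the Ore condition and let $w\colon y'\to y$ be marked. If $u$ is a cell of positive dimension in $A(x,y')$ and $wu$ is invertible, then $uv$ is invertible for some marked $v\colon x'\to x$.
\end{lma}

\begin{proof}
We use downward induction on the dimension of $u$. Above dimension $d$ there is nothing to prove. Marked 1-cells are closed under composition, so we may whisker all the data with a marked 1-cell finitely many times, and we suppress this in the notation.

Let $u\colon a\to b$. The Ore condition, applied to an inverse of $wu$, gives a cell $u'\colon b\to a$ such that $wu'$ is inverse to $wu$. So there is an invertible cell from $w(u'\circ u)$ to $w1_a$. The Ore condition, applied to this cell, gives $t\colon u'\circ u\to1_a$ with $wt$ invertible. By induction we may assume that $t$ is invertible. In the same way we arrange that $u\circ u'\simeq1_b$.
\end{proof}

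Let $I_x$ be the full subcategory of $\calA_{/x}$ spanned by the marked 1-cells. A colimit of a contravariant functor indexed by a subcategory $J$ of $I_x$ is understood to be taken over $J^{\op}$.

\begin{prop}\label{onestep}
Let $A$ be locally complete.
\begin{enumerate}
\item If $A$ satisfies the Ore condition, then each $I_x$ is cofiltered, and the functor $\colim_{I_x}A(x',-)$ inverts the marked 1-cells.
\item Suppose that for each $x$ there is a cofiltered full subcategory $J_x\subseteq I_x$ such that $\colim_{J_x}A(x',-)$ inverts the marked 1-cells. Then $A$ satisfies the Ore condition, and the canonical map
$$
\colim_{J_x}A(x',y)\longrightarrow(LA)(x,y)
$$
is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $w\colon y'\to y$ be marked and let $k\ge0$. We claim that every square of spaces
\begin{equation}\label{lifting}
\vcenter{\xymatrix@R=1.8em{S^{k-1}\ar[r]\ar[d] & \calA(z,y')\ar[d]^{w_*}\\ D^k\ar[r] & \calA(z,y)}}
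\end{equation}
has a diagonal filler after precomposition with a marked 1-cell $z'\to z$. Decompose the sphere into hemispheres. Since the homs of $A$ are complete, the top map is a frame $\sigma$ of length $k$ in $A(z,y')$ whose cells of positive dimension are invertible. The bottom map is an object $e$ of $A(z,y)(w\sigma)$, which is invertible if $k\ge1$. The Ore condition gives $u$ and an equivalence $wu\simeq ev$. If $k\ge1$, we may take $u$ to be invertible by Lemma \ref{invertible}. These data form a filler.

An $\infty$-category is cofiltered if every finite set of objects receives maps from one object, and every map from a sphere to a mapping space becomes null-homotopic after a precomposition \cite[5.3.1.1, 5.3.1.13]{HTT}. The category $I_x$ contains $1_x$, and the case $k=0$ of the claim gives a common predecessor for any two objects. The mapping space from $w_1\colon x_1\to x$ to $w_2\colon x_2\to x$ is the fibre of $(w_2)_*\colon\calA(x_1,x_2)\to\calA(x_1,x)$ over $w_1$. A sphere in this fibre is a square (\ref{lifting}) with constant bottom map. So it becomes null-homotopic after precomposition with some marked $v$, and $w_1v$ lies in $I_x$. Hence $I_x$ is cofiltered.

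Now consider $w_*\colon\colim_{I_x}A(x',y')\to\colim_{I_x}A(x',y)$. A frame of its domain, together with a cell on the image frame, comes from some stage $x_1\to x$. By the Ore condition the cell lifts at a later stage $x'\to x_1\to x$. So $w_*$ is an equivalence by Lemma \ref{whitehead}.

(2) Write $F=\colim_{J_x}A(x',-)$, and let $w$, $\sigma$ and $e$ be as in Definition \ref{ore}. Since $F(w)$ is an equivalence, there are a cell $u$ of $F(y')$ and an equivalence $wu\simeq e$ in $F(y)(w\sigma)$. Both come from some stage $v\colon x'\to x$, and this is the Ore condition.

To compute $LA$ we work one level at a time. For $k\in\Delta^\omega$, let $A^k$ be the Segal space $A_{\bullet,k}$. Its space of objects is $A_0$, its mapping spaces are the $A(x,y)_k$, and it receives a canonical map from $A^0$. Let $\hat A^k$ be the $\infty$-categorical localization of $A^k$ at the marked 1-cells, viewed as a Segal space that still has $A_0$ as its space of objects. This is functorial in $k$.

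Let $G\colon A^k\to\calS$ be any functor that inverts the marked 1-cells. Since $J_x$ is weakly contractible,
$$
\Map(F_k,G)\simeq\lim_{J_x}G(x')\simeq G(x)\simeq\Map(A^k(x,-),G).
$$
The functor $F_k$ itself inverts the marked 1-cells, so it is the reflection of $A^k(x,-)$ into such functors. By the Yoneda lemma, $\hat A^k(x,-)$ is this reflection too. It follows that the map
$$
F(y)_k\longrightarrow\colim_{J_x}\hat A^k(x',y)\simeq\hat A^k(x,y),
$$
which is natural in $k$, is an equivalence. So the $\hat A^k$ form a flagged category $\hat A$ with homs $\hat A(x,y)\simeq F(y)$, and these lie in $\Cat_d$.

Let $Z\in\Cat_d$. Each $Z^l$ is a complete Segal space, so $\Map(\hat A^k,Z^l)$ is the union of those components of $\Map(A^k,Z^l)$ that invert the marked 1-cells. Taking ends, $\Map(\hat A,Z)$ is the space of marked maps $A\to Z$. So $LA$ is the localization of $\hat A$ at its invertible cells, and it has the same homs as $\hat A$ by {\bf L3}.
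\end{proof}

\subsection{Fractions in all dimensions}
\begin{dfn}\label{calculus}
A marked category $B$ \emph{admits a calculus of fractions} if $B(\sigma)^L$ satisfies the Ore condition for every frame $\sigma$ of $B$. In that case we call $LB$ its \emph{category of fractions}.
\end{dfn}

For a strict $n$-category this is checked from the top down. The marked $n$-cells must satisfy the conditions of Gabriel and Zisman in each category of $(n-1)$-cells. After forming these categories of fractions, the marked $(n-1)$-cells must satisfy Pronk's conditions, and so on. Note that the iterated homs of $B$ admit a calculus of fractions whenever $B$ does. Also, every object of $\Cat_d$ admits one.

We define a \emph{denominator} $\rho$ for a frame $\sigma$ by induction. The empty frame has only the empty denominator. A denominator for $(x,y;\sigma')$ consists of a marked 1-cell $v\colon x'\to x$ and a denominator for the frame $\sigma'v$ of $B(x',y)$. So a denominator for a frame of length $k$ is a list of marked cells of dimensions $1,\dots,k$. Whiskering with these cells in turn gives a frame $\sigma\rho$ and a map $B(\sigma)\to B(\sigma\rho)$. The corresponding map $(LB)(\sigma)\to(LB)(\sigma\rho)$ is an equivalence. Hence every object $u$ of $B(\sigma\rho)$ determines an object $u\rho^{-1}$ of $(LB)(\sigma)$, which we call a \emph{fraction}. The following result contains Theorem \ref{introA}.

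\begin{thm}\label{GZthm}
Let $B$ be a marked category that admits a calculus of fractions.
\begin{enumerate}
\item The categories $I_x$ of $B^L$ are cofiltered, and $(LB)(x,y)\simeq\colim_{I_x}L(B(x',y))$.
\item For each frame $\sigma$ of $B$, every object of $(LB)(\sigma)$ is equivalent to a fraction.
\item If $B$ is $n$-dimensional, then so is $LB$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{onestep} for $B^L$, together with {\bf L2}.

For (2) we use induction on the length of $\sigma$. For the empty frame this is {\bf L3}. Let $\xi$ be an object of $(LB)(x,y;\sigma')$. By (1) there is a marked $v\colon x'\to x$ such that $\xi v$ comes from an object of $L(B(x',y))(\sigma'v)$. That object is a fraction by the induction hypothesis for $B(x',y)$.

Part (3) is trivial for $n=\omega$, and for $n=0$ we have $LB=B$. For other $n$ it follows by induction from (1) and {\bf L3}, since a filtered colimit of $(n-1)$-dimensional categories is $(n-1)$-dimensional.
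\end{proof}

\begin{rmk}
Part (1) also addresses the size problem that motivates \cite{PP,PS}. Let $B$ be large, with small homs. Suppose that each $I_x$ has a small set of objects such that every object of $I_x$ receives a map from one of them. The full subcategory on this set is then coinitial in the cofiltered category $I_x$. So $LB$ has small homs.
\end{rmk}

\subsection{Some basic properties}
We give limits of marked categories the marking in which a cell is marked when all its projections are.

\begin{lma}\label{products}
The class of marked categories $B$ for which $B^L$ satisfies the Ore condition is closed under coproducts and finite products.
\end{lma}

\begin{proof}
The functor $B\mapsto B^L$ preserves coproducts and, by {\bf L1}, finite products. In a coproduct, the data of Definition \ref{ore} lie in one summand. In a product we find $v$ and $u$ in each factor separately.
\end{proof}

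\begin{prop}\label{pullback}
Let $P\to Z\leftarrow Q$ be maps of marked categories, where $Z\in\Cat_d$ and both $P$ and $Q$ admit a calculus of fractions. Then $B=P\times_ZQ$ admits a calculus of fractions, and $LB\to LP\times_ZLQ$ is an equivalence.
\end{prop}

\begin{proof}
We first consider the locally complete category $B'=P^L\times_ZQ^L$. Since $Z$ is complete, its underlying $\infty$-category is the pullback $\calP\times_\calZ\calQ$ of those of $P^L$, $Z$ and $Q^L$. Let $b$ be an object of $B'$ with projections $x_1$, $x_2$ and $z$. Both $I_{x_1}$ and $I_{x_2}$ map to the contractible subcategory of terminal objects in $\calZ_{/z}$. Hence $I_b\simeq I_{x_1}\times I_{x_2}$, and this is cofiltered. Filtered colimits commute with pullbacks, so Theorem \ref{GZthm} gives
$$
\colim_{I_b}B'(b',c)\simeq(LP\times_ZLQ)(b,c).
$$
As a functor of $c$, the right-hand side inverts the marked 1-cells. By Proposition \ref{onestep}, $B'$ satisfies the Ore condition and $LB'\to LP\times_ZLQ$ is fully faithful. It is essentially surjective by {\bf L3}, so it is an equivalence.

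The map $B\to B'$ is the identity on objects, and every marked 1-cell of $B'$ comes from a marked 1-cell of $B$ up to a path. Each hom of $B$ is a pullback of the kind considered in the proposition, and $B(b,c)\to B'(b,c)$ is its comparison map. We now show by induction on $m$ that $L_m$ inverts the comparison maps $B\to LP\times_ZLQ$ of all such pullbacks at once. For $m=-1$ this holds because they are essentially surjective. If it holds for $m-1$, then $L_m$ inverts $B\to B'$ by Lemma \ref{shift}, and the first paragraph gives the statement for $m$.

By {\bf L4}, $LB\simeq LP\times_ZLQ$. Applying this to the homs of $B$ gives $B^L\simeq B'$, which satisfies the Ore condition. The same argument applies to every iterated hom of $B$.
\end{proof}

Definition \ref{calculus} refers to the localized homs, which are weak categories. The next result shows that it is nevertheless an elementary condition on the strict category. It is not needed in the rest of the paper.

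\begin{prop}\label{elementary}
For finite $n$, the objects of $\Frac_{n,d}$ are the models of a single first-order sentence in the language of strict $n$-categories with a predicate for the marked cells. The functors in $\calW$ are likewise defined by a single sentence.
\end{prop}

\begin{proof}
A class of structures that is closed under isomorphism is defined by one sentence if both it and its complement are closed under ultraproducts \cite[\S6.1]{CK}. For flagged categories, we define $\prod_\calU$ as the usual filtered colimit of products. It commutes with taking homs and with taking components of spaces of objects. So every frame in an ultraproduct comes from a family of frames, and similarly for cells up to equivalence.

We show by induction on $n$ that $C=\prod_\calU C_i$ admits a calculus of fractions if and only if almost all $C_i$ do, and that in this case $LC\simeq\prod_\calU LC_i$. The case $n=0$ is clear. By induction, all homs of $C$ admit a calculus of fractions if and only if all homs of $C_i$ do for almost all $i$. Assume that this is so. Then $C^L\simeq\prod_\calU C_i^L$. An instance of Definition \ref{ore} in $C^L$ is a family of instances in the $C_i^L$, and it has a solution if and only if almost all of these do. Only the lengths $0,\dots,n$ matter, so this proves the first assertion.

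The map $LC\to\prod_\calU LC_i$ is essentially surjective. By Theorem \ref{GZthm}(1), a frame of $(LC)(x,y)$ comes from a stage $(v_i)$. A family of cells on the image frames comes from later stages $v_i'\to v_i$, and these form a stage $(v_i')$ of $I_x$. So the map is an equivalence by Lemma \ref{whitehead}.

Finally, for $n$-dimensional categories only frames of length at most $n+1$ matter in Lemma \ref{whitehead}. So an ultraproduct of functors lies in $\calW$ if and only if almost all of them do.
\end{proof}

\section{Multicategories and envelopes}\label{envelopes}
In this section we associate a multicategory to a weak algebra, and we compare the envelope of this multicategory with the algebra.

\subsection{Polynomial monads}
A \emph{polynomial monad} with a set $I$ of sorts is a monad on $\Set^I$ of the form
$$
TX(i)=\coprod_{t\in\mathrm{Op}(i)}\ \prod_{\ell\in\mathrm{in}(t)}X(i_\ell),
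$$
where the sets $\mathrm{in}(t)$ are finite and the unit and multiplication are cartesian. We write $t(x_\ell)$ for a typical element. The identity monad is an example. So is the monad whose algebras are the functors on a given small category.

A \emph{$T$-algebra} in an $\infty$-category with finite products is a product-preserving functor on the opposite of the category of finitely generated free $T$-algebras. Its values at the sorts are its \emph{components}. In an ordinary category this is an algebra in the usual, strict sense. The $\infty$-category $\Alg_T(\calS)$ is freely generated under sifted colimits by the finitely generated free algebras, and sifted colimits in it are computed on components \cite[\S5.5.8]{HTT}. In particular, the free algebra on a family of sets is the ordinary one.

\subsection{Multicategories}
Fix $T$ and a family of sets $S\in\Set^I$, which we regard as contained in $TS$. A \emph{$T$-multicategory} $M$ with objects $S$ consists of sets $M(s,z)$ for $i\in I$, $s\in S(i)$ and $z\in TS(i)$, with identities $1_s\in M(s,s)$ and an associative and unital composition
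$$
M(s,t(s_\ell))\times\prod_{\ell\in\mathrm{in}(t)}M(s_\ell,z_\ell)\longrightarrow M(s,t(z_\ell)).
$$
This is Burroni's notion \cite{Bur,Lei}, with the arrows reversed so as to produce right fractions.

The arrows of the free multicategory on a family of sets $G(s,z)$ are the finite rooted trees with vertices labelled by elements of $G$. A vertex labelled by $g\in G(s,t(s_\ell))$ has one edge towards the root, coloured $s$, and has its other edges indexed by $\mathrm{in}(t)$ and coloured $s_\ell$. The trees without vertices are the identities. It follows that these multicategories are the algebras for a polynomial monad $T'$, whose sorts are the pairs $(s,z)$. Its operations are trees, and the inputs of a tree are its vertices. This is the slice construction of Baez and Dolan \cite{BD,KJBM}.

The \emph{envelope} of $M$ is the $T$-algebra $EM$ in categories whose algebra of objects is $TS$ and whose homs are
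\begin{equation}\label{env}
EM(t(s_\ell),z)=\coprod_{(z_\ell)\colon t(z_\ell)=z}\ \prod_{\ell\in\mathrm{in}(t)}M(s_\ell,z_\ell).
\end{equation}
Composition comes from that of $M$, and $T$ acts by concatenating lists of arrows; see \cite{Her1,Lei}. We call the entries of such a list its \emph{factors}. Note that $EM(s,z)=M(s,z)$ for $s\in S$.

We identify $EM$ with its nerve, which is a simplicial $T$-algebra. In each degree and sort, it is a coproduct of finite products of components of $M$. Each simplicial operator and each $T$-operation sends a summand to a summand by means of $T'$-operations. So the same formulas define $EM$ for a $T'$-algebra $M$ in $\calS$ or in $\Seg$. In the first case we obtain a functor
$$
E\colon\Alg_{T'}(\calS)\longrightarrow\Fun(\Delta^{\op},\Alg_T(\calS))_{TS/}
$$
that preserves sifted colimits, where $TS$ denotes the constant simplicial algebra. In the second case $EM$ is a $T$-algebra in $\Seg$, with objects $TS$ and homs (\ref{env}).

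\subsection{The multicategory of a weak algebra}
The next lemma says that the envelope of a free multicategory is free in the weak sense as well. All the coherence that we need will come from it.

\begin{lma}\label{free}
Let $A$ be a $T$-algebra in Segal spaces, with a map of algebras $p\colon TS\to A_0$. For every family of sets $G$, restriction to the generators is an equivalence
$$
\Map_{TS/}(E(T'G),A)\simeq\prod_{(s,z)}\ \prod_{g\in G(s,z)}A(ps,pz).
$$
\end{lma}

\begin{proof}
Write $X=E(T'G)$. A chain of $m$ arrows starting at $t(s_\ell)$ is obtained uniquely by applying $t$ to chains starting at the $s_\ell$. So $X_m$ is the free $T$-algebra on the family $Y_m$ of chains that start at an element of $S$.

The composite of such a chain is a tree $\tau$. Its factorizations in $X$ correspond to the \emph{rooted subtrees} of $\tau$, that is, the sets of vertices that are closed under moving towards the root. So an element of $Y_m$ is a tree together with a chain of rooted subtrees
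$$
\emptyset=\tau_0\subseteq\tau_1\subseteq\dots\subseteq\tau_m=\tau.
$$
Degeneracies repeat a term, so each element is uniquely a degeneracy of a strictly increasing chain. For $0<j<m$ the face $d_j$ omits $\tau_j$, and $d_m$ replaces $\tau$ by $\tau_{m-1}$. The face $d_0$ is a $T$-operation applied to chains in the trees that lie above the leaves of $\tau_1$.

Let $X^1\subseteq X$ be generated by the chains whose tree has at most one vertex. It is obtained from $TS$ by freely attaching a 1-simplex from $s$ to $z$ for each $g\in G(s,z)$.

Now consider the strictly increasing chains whose tree has at least two vertices. Call such a chain \emph{special} if $\tau_1$ consists of the root vertex alone; then $m\ge2$. Each of the others is $d_1y$ for a unique special chain $y$. If $y$ is special, then $d_jy$ is special with the same tree for $1<j<m$, while $d_0y$ and $d_my$ involve only trees with fewer vertices.

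Order the special chains first by the number of vertices of $\tau$ and then by $m$. We have just seen that the horn $\Lambda^m_1$ of $y$ lies in the subalgebra generated by $X^1$ and the earlier special chains. Adjoining $y$ adds, in each degree, the degeneracies of $y$ and $d_1y$ as new free generators. These correspond bijectively to the simplices of $\Delta^m$ that are not in $\Lambda^m_1$. So $X$ is obtained from $X^1$ by a sequence of pushouts of coproducts of maps
$$
T(\Lambda^m_1)\longrightarrow T(\Delta^m),\qquad m\ge2.
$$
In each degree, these pushouts and the ones defining $X^1$ have the form $T(K)\amalg T(K')=T(K\amalg K')$ for families of sets $K$ and $K'$. So they are also pushouts in $\Alg_T(\calS)$.

For a Segal space, restriction along an inner horn inclusion is an equivalence of mapping spaces \cite[\S3]{JT}. Hence $\Map_{TS/}(X,A)\simeq\Map_{TS/}(X^1,A)$, and this is the stated product.
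\end{proof}

\begin{prop}\label{counit}
Let $A$ be a $T$-algebra in $\Seg$, with a map of algebras $p\colon TS\to A_0$. There are a $T'$-algebra $UA$ in $\Seg$ and a map of $T$-algebras $\varepsilon\colon E(UA)\to A$, given by $p$ on objects, such that
$$
UA(s,z)=E(UA)(s,z)\longrightarrow A(ps,pz)
$$
is an equivalence for every sort $(s,z)$ of $T'$.
\end{prop}

\begin{proof}
First let $A$ be a $T$-algebra in Segal spaces. For a finitely generated free $T'$-algebra $F$, put $UA(F)=\Map_{TS/}(EF,A)$. By Lemma \ref{free} this sends finite coproducts to products. So $UA$ is a $T'$-algebra in $\calS$, with components $A(ps,pz)$. There is a natural equivalence
$$
\Map(M,UA)\simeq\Map_{TS/}(EM,A),
$$
because both sides send sifted colimits in $M$ to limits, and they agree on finitely generated free algebras. So $U$ is a right adjoint of $E$, defined on the algebras in Segal spaces. In particular, $UA$ and the counit $\varepsilon$ are functorial in $A$. Taking $M$ to be free on one generator shows that $\varepsilon$ induces the stated equivalence.

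If $A$ is a $T$-algebra in $\Seg$, we apply this to the algebras $A_{\bullet,k}$ for $k\in\Delta^\omega$. They all have the same objects, so they form a diagram under $TS$. The resulting $T'$-algebra has components $A(ps,pz)$, which are flagged categories.
\end{proof}

\section{The construction of the strict model}\label{construction}
We now add markings to the constructions of the previous section and iterate them. A \emph{marked $T$-algebra} is a $T$-algebra in $\Seg^+$. So its components are marked and its operations preserve marked cells. Localizations, and properties such as the Ore condition, are always understood componentwise.

\subsection{Marked envelopes}
Let $A$ be a marked $T$-algebra. Choose a family of sets $S$ and a map $S\to A_0$ that is surjective on path components, and extend it to $p\colon TS\to A_0$. We mark $UA(s,z)$ as the hom $A(ps,pz)$ is marked. Since $\varepsilon$ is a map of $T$-algebras, composition in $UA$ is given by $T$-operations and composition in $A$. So $UA$ is a marked $T'$-algebra.

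Let $q\colon M\to UA$ be a map of marked $T'$-algebras. We mark $EM$ as follows.
\begin{itemize}
\item A 1-cell is marked if $q$ sends each of its factors to a marked 1-cell of $A$.
\item A $k$-cell with $k\ge2$ is marked if each of its factors is a marked $(k-1)$-cell of $M$.
\end{itemize}
These cells contain the identities and are closed under composition and $T$-operations, because the same is true in $A$ and $M$. The map $\varepsilon\circ Eq\colon EM\to A$ preserves them, since each cell of $EM$ is a $T$-operation applied to its factors. Taking $q$ to be the identity, we obtain a marked $T$-algebra $E(UA)$.

\begin{lma}\label{envfrac}
If $A^L$ satisfies the Ore condition, then so does $E(UA)^L$, and $L\varepsilon$ is an equivalence.
\end{lma}

\begin{proof}
Write $D=E(UA)^L$. For $s\in S$, the map $D(s,z)\to A^L(ps,pz)$ is an equivalence, and it preserves and reflects marked 1-cells. For an object $z$ of $D$, let $J_z\subseteq I_z$ be the full subcategory on the marked 1-cells whose source lies in $S$. Then $\varepsilon$ induces a fully faithful functor $J_z\to I_{pz}$. It is essentially surjective because $S\to A_0$ is surjective on components. By Proposition \ref{onestep}, $J_z$ is therefore cofiltered, and
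$$
\colim_{J_z}D(s,y)\simeq\colim_{I_{pz}}A^L(x',py)\simeq(LA)(pz,py),
$$
naturally in $y$. The right-hand side inverts the marked 1-cells of $D$. By Proposition \ref{onestep}(2), $D$ satisfies the Ore condition and $L\varepsilon$ is fully faithful. It is essentially surjective by the choice of $S$.
\end{proof}

\subsection{The construction}
We prove the existence of strict models for all polynomial monads at once. This is what makes the induction work, and it also gives strict models of diagrams.

\begin{thm}\label{model}
Let $0\le n\le\omega$ and let $T$ be a polynomial monad. Let $A$ be a marked $T$-algebra whose components are $n$-dimensional and admit a calculus of fractions. Then there is a map $q\colon R\to A$ of marked $T$-algebras such that the components of $R$ are strict $n$-categories that admit a calculus of fractions, and $Lq$ is an equivalence.
\end{thm}

\begin{proof}
Put $T_0=T$ and $A_0=A$; in this proof, subscripts number the stages of the construction. Given a marked $T_j$-algebra $A_j$, choose a family of sets $S_j$ that surjects onto the path components of its spaces of objects. Put $T_{j+1}=T_j'$ and $A_{j+1}=UA_j$. We write $E_j$ for the corresponding envelope and $\varepsilon_j\colon E_jA_{j+1}\to A_j$ for the counit. The components of $A_{j+1}$ are homs of components of $A_j$. So they all admit a calculus of fractions.

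\smallskip\noindent\emph{Step 1: the strict algebra.}
We construct $T_j$-algebras $R_j$ in strict $\omega$-categories and maps $q_j\colon R_j\to A_j$ such that
\begin{equation}\label{recursion}
R_j=E_jR_{j+1}\quad\mbox{ and }\quad q_j=\varepsilon_j\circ E_jq_{j+1}.
\end{equation}
If $n$ is finite, the components of $A_n$ are sets. We let $q_n$ be the identity of $R_n=A_n$, and we use (\ref{recursion}) as the definition for $j<n$. By (\ref{env}), the components of $R_j$ are strict $(n-j)$-categories.

If $n=\omega$, put $R_j^r=E_jE_{j+1}\cdots E_{j+r-1}A_{j+r}$. The counits give a tower
$$
\cdots\longrightarrow R_j^2\longrightarrow R_j^1\longrightarrow R_j^0=A_j.
$$
Let $k=([k_1],[k_2],\dots)$, and suppose that $k_i=0$ for some $i\le r$. We claim that the value of $R_j^r$ at $k$ is discrete, and that $R_j^{r+1}\to R_j^r$ is an equivalence at $k$. If $i=1$, both values are $T_jS_j$. If $i>1$, the claim follows by induction on $i$, because the value of $E_jM$ at $k$ is a coproduct of finite products of values of $M$ at $([k_2],[k_3],\dots)$. So the tower is eventually constant and discrete at each $k$. Its limit $R_j$ is therefore strict, and it satisfies (\ref{recursion}) with $q_j$ the projection.

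\smallskip\noindent\emph{Step 2: the marking.}
We mark $R_j=E_jR_{j+1}$ by the two rules above. The rule for 1-cells refers only to $q_{j+1}$, and the rule for $k$-cells refers only to the marked $(k-1)$-cells of $R_{j+1}$. So this is a definition by induction on $k$, for all $j$ at once. The same induction shows that the marked $k$-cells contain the identities, are closed under composition and $T_j$-operations, and are preserved by $q_j$. It also shows that all $k$-cells of $R_j$ are marked if all those of $A_j$ are. So $q_j$ is a map of marked $T_j$-algebras.

\smallskip\noindent\emph{Step 3: the localization.}
We show by induction on $m$ that $L_m$ inverts all the $q_j$. Each $q_j$ is surjective on path components of spaces of objects, which gives the case $m=-1$. Let $m\ge0$ and $j<n$. The map
$$
E_jq_{j+1}\colon R_j\longrightarrow E_jA_{j+1}
$$
is the identity on objects. Every marked 1-cell of its codomain lifts to a marked 1-cell up to a path, since $q_{j+1}$ is surjective on components. On homs it is a coproduct of finite products of components of $q_{j+1}$. So $L_{m-1}$ inverts it on homs, by {\bf L1} and the induction hypothesis. By Lemma \ref{shift}, $L_m$ inverts $E_jq_{j+1}$. It inverts $\varepsilon_j$ by Lemma \ref{envfrac}, and so it inverts $q_j$. We conclude from {\bf L4} that every $Lq_j$ is an equivalence.

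\smallskip\noindent\emph{Step 4: the Ore condition.}
Let $j<n$. By Step 3 and {\bf L1}, the map $R_j^L\to(E_jA_{j+1})^L$ is an equivalence of marked categories. So $R_j^L$ satisfies the Ore condition by Lemma \ref{envfrac}. For finite $n$ the condition is trivial for $R_n$.

Now let $\sigma$ be a frame of length $k\ge1$ in a component of $R_j$. By (\ref{env}), the marked category $R_j(\sigma)$ is a coproduct of finite products of categories $R_{j+1}(\sigma')$, with $\sigma'$ of length $k-1$. By Lemma \ref{products} and induction on $k$, the category $R_j(\sigma)^L$ satisfies the Ore condition. So we may take $R=R_0$ and $q=q_0$.
\end{proof}

Taking $T$ to be the identity monad and $A$ to be an object of $\Cat_{n,d}$, we obtain the following.

\begin{cor}\label{surjective}
Every object of $\Cat_{n,d}$ is the category of fractions of a marked strict $n$-category.
\end{cor}

Other choices of $T$ give further results. For instance, every weak monoidal $n$-category is the category of fractions of a strict monoid in marked strict $n$-categories.

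\begin{eg}
Let $X$ be a weak $n$-category with $n\ge3$, and let $R$ be its strict model. The objects of $R$ are chosen objects of $X$, and its 1-cells are paths of chosen 1-cells. A 2-cell out of a path $f_1,\dots,f_r$ is a list of $r$ trees. Each vertex of these trees is a 2-cell of $X$ from one chosen 1-cell to the composite of a path. The 2-cell is marked when each tree composes to an invertible cell of $X$. Every path receives a marked 2-cell from a path of length one, which represents its composite.

The identity of an object $x$ is the empty path, and the only cells out of it are identities. So the Eckmann--Hilton argument, on which Simpson's counterexample rests, has nothing to act on. The 2-cells $1_x\Rightarrow1_x$ of $X$ appear only as fractions. Their denominators are marked 2-cells from a path of length one to the empty path.
\end{eg}

\section{The homotopy theory of categories of fractions}\label{homotopy}
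The goal of this section is to show that the strict model of a weak category, or of a string of functors, is unique up to a contractible space of choices. By Theorem \ref{GZthm}(3), localization restricts to a functor $L\colon\Frac_{n,d}\to\Cat_{n,d}$.

We use the following theorem of Mazel-Gee \cite{MG}. Let $\mathcal{C}$ be an $\infty$-category with a wide subcategory $\calW$. Let $\Fun([m],\mathcal{C})^\calW$ be the category of functors $[m]\to\mathcal{C}$ and natural transformations with components in $\calW$. Then $\mathcal{C}[\calW^{-1}]$ is the complete Segal space generated by the simplicial space $[m]\mapsto|\Fun([m],\mathcal{C})^\calW|$. As usual, we apply this in a larger universe.

\subsection{The equivalence}
\begin{proof}[Proof of Theorem \ref{introB}]
By Mazel-Gee's theorem it suffices to show, for each $m\ge0$, that $L$ induces an equivalence of spaces
$$
|\Fun([m],\Frac_{n,d})^\calW|\longrightarrow\Map([m],\Cat_{n,d}).
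$$
Fix a diagram $X\colon[m]\to\Cat_{n,d}$. The fibre over $X$ is the classifying space of the $\infty$-category $\mathcal{M}_X$ of diagrams $C\colon[m]\to\Frac_{n,d}$ equipped with an equivalence $LC\simeq X$. Recall that $L$ is a reflection and that $\Frac_{n,d}$ is a full subcategory of $\Seg^+$. So $\mathcal{M}_X$ is the full subcategory of $\Fun([m],\Seg^+)_{/X}$ on the maps $C\to X$ for which $C$ takes values in $\Frac_{n,d}$ and $LC\to X$ is an equivalence. We have to show that it is weakly contractible.

Theorem \ref{model}, for the monad whose algebras are functors on $[m]$, gives an object $C'\to X$ of $\mathcal{M}_X$. After subdivision, any map from a sphere to $|\mathcal{M}_X|$ is represented by a functor from a finite poset. So it is enough to connect every functor
$$
K\longrightarrow\mathcal{M}_X,\qquad k\mapsto(C_k\to X),
$$
with $K$ a finite poset, to the constant functor at $C'$ by natural transformations.

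The pullbacks $B_k=C_k\times_XC'$ form a diagram $B\colon K\times[m]\to\Seg^+$. Its values are $n$-dimensional, since sets are closed under pullbacks. By Proposition \ref{pullback} they admit a calculus of fractions, and
$$
LB_k\simeq LC_k\times_XLC'\simeq X.
$$
Apply Theorem \ref{model} to the monad whose algebras are functors on $K\times[m]$. We obtain a diagram $R\colon K\times[m]\to\Frac_{n,d}$ and a map $R\to B$ that is inverted by $L$. So $k\mapsto(R_k\to B_k\to X)$ is a functor $K\to\mathcal{M}_X$. The two projections give natural transformations
$$
C_k\longleftarrow R_k\longrightarrow C'
$$
over $X$, as required.
\end{proof}

\subsection{Homotopy types}
Let $d=0$. Then $\Cat_d=\calS$ consists of the constant functors, and all cells of a marked category are marked. So for a strict $n$-category $C$, the space $LC$ is the colimit of its multisimplicial nerve. This is its classifying space. The objects of $\Frac_{n,0}$ are the Ore $n$-categories, and $\calW$ consists of the functors that induce weak homotopy equivalences.

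\begin{proof}[Proof of Theorem \ref{introC}]
The first statement is Theorem \ref{introB} for $d=0$. For the second, let $\sigma$ be the frame of length $k$ formed by an object $x$ and its iterated identities. Then $\pi_k(LC,x)$ is the set of components of $(LC)(\sigma)$, and Theorem \ref{GZthm}(2) applies.
\end{proof}

The strict $n$-groupoids of Kapranov and Voevodsky are Ore $n$-categories. Indeed, a weakly invertible 1-cell $w$ of $C(\sigma)$ is invertible in $C(\sigma)^L$, so one may take $v$ to be an identity in Definition \ref{ore}. So the class that they considered was too small, and Theorem \ref{introC} gives an enlargement that suffices.

\begin{rmk}\label{needed}
It is not enough to take fractions with respect to 1-cells. Suppose that the homs of an Ore $n$-category $C$ are strict groupoids. By Theorem \ref{GZthm}(1), the loop spaces of $LC$ are filtered colimits of classifying spaces of strict groupoids. The universal covers of the components of such a classifying space are products of Eilenberg--Mac Lane spaces \cite{Ara}. So precomposition with the Hopf map, from $\pi_2$ to $\pi_3$, vanishes on $\Omega LC$. It does not vanish on $\Omega S^3$. Hence the 4-type of $S^3$ needs non-invertible denominators of dimension greater than one.
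\end{rmk}

\section{Conclusions}\label{conc}
We have extended the calculus of fractions to all dimensions and shown that it accounts for all the weakness of weak $n$-categories. Strict $n$-categories with a calculus of fractions form a model for weak $n$-categories in which every law of composition holds strictly and only invertibility is relaxed. This is a different statement from Simpson's conjecture, which keeps weak inverses and relaxes the units, and we make no claim about that conjecture.

Several questions remain. Theorem \ref{introB} is an equivalence of localizations, and we do not know whether it comes from a Quillen model structure whose fibrant objects are the categories that admit a calculus of fractions. Proposition \ref{elementary} does not exhibit its axioms, and a short explicit list for $n=3$ would be useful. In view of Remark \ref{needed}, one may also ask in how many dimensions denominators are needed for a given $n$. Finally, our markings contain all cells above some dimension. This is used in Lemma \ref{invertible} and in {\bf L4}, and removing it would extend the results to $(\infty,\infty)$-categories.

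\end{document}
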